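\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}
\title{Long-time behavior of perfectly matched layers\\ around bounded scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider B\'erenger's perfectly matched layer for the wave equation in a cube of $\R^3$, with variable absorptions and a smooth scatterer that may be trapping. The layer is shown to be {\em passive} up to a defect that is exponentially small in the frequency. As a consequence, a sufficiently thick and absorbing layer is stable, and its error is exponentially small in the total absorption, uniformly in time and with no loss of derivatives. For nontrapping scatterers any thickness is allowed. Conversely, every layer is exponentially unstable for some smooth scatterer.
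\end{abstract}

\section{Introduction}

This paper studies the behavior for large times of the perfectly matched layer (PML) of B\'erenger \cite{Ber}, when it is used to truncate an acoustic scattering problem. Let $\mathcal O\subset\R^3$ be a bounded open set, possibly empty, with $C^\infty$ boundary and such that $\Omega=\R^3\setminus\overline{\mathcal O}$ is connected. The scattering problem reads
\begin{equation}\label{wave}
\left\{\begin{array}{ll}
\rho\,u_{tt}-\ddiv(A\nabla u)=0&\hbox{in }\Omega\times(0,\infty),\\
u=0&\hbox{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0,\quad u_t(\cdot,0)=u_1&\hbox{in }\Omega,
\end{array}\right.
\end{equation}
where the function $\rho>0$ and the real symmetric matrix $A>0$ are smooth on $\overline\Omega$. We write $Q_r=(-r,r)^3$ and $\Omega_r=\Omega\cap Q_r$, and we fix $0<a<a'<b$. The set $\overline{\mathcal O}$ and the supports of $\rho-1$ and $A-I$ are contained in $Q_a$, and the triple $(\mathcal O,\rho,A)$ is called the scatterer. The data $u_0\in H^1_0(\Omega)$ and $u_1\in L^2(\Omega)$ vanish outside $Q_a$.

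The PML is an artificial dispersive medium that fills $Q_L\setminus Q_b$ for some $L>b$. Given absorption profiles $\sigma_j=\sigma_j(x_j)$, $j=1,2,3$, each derivative $\partial_j$ is replaced by the operator with memory
\[
\tilde\partial_j v(x,t)=\partial_jv(x,t)-\int_0^t\sigma_je^{-\sigma_j(t-\tau)}\partial_jv(x,\tau)\,d\tau ,
\]
and one solves
\begin{equation}\label{pml}
\left\{\begin{array}{ll}
\rho\,u^\sigma_{tt}-\tilde\nabla\cdot(A\tilde\nabla u^\sigma)=0&\hbox{in }\Omega_L\times(0,\infty),\\
u^\sigma=0&\hbox{on }\partial\Omega_L\times(0,\infty),\\
u^\sigma(\cdot,0)=u_0,\quad u^\sigma_t(\cdot,0)=u_1&\hbox{in }\Omega_L.
\end{array}\right.
\end{equation}
In the unknowns $p=p_1+p_2+p_3=u^\sigma_t$ and $v=A\tilde\nabla u^\sigma$, this is B\'erenger's split system $\rho(\partial_t+\sigma_j)p_j=\partial_jv_j$, $(\partial_t+\sigma_j)v_j=(A\nabla p)_j$. The energy in the computational domain is
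\[
\E(t)=\frac12\int_{\Omega_L}\big(\rho|u^\sigma_t|^2+|A^{1/2}\tilde\nabla u^\sigma|^2\big)\,dx .
\]
The long-time stability problem asks whether, for a fixed layer, $\E(t)$ stays bounded and $u^\sigma$ stays close to $u$ for all $t\geq0$.

In \cite{BJ,BGIK} energy decay is obtained for constant absorptions; see \cite{DK} for a survey. In \cite{HR} well-posedness is proved in a box with variable absorptions, for Pauli's equations. In \cite{DJ,BK} explicit representations of the solution give stability and time-dependent error bounds for homogeneous media, with flat layers or in waveguides. In \cite{CW} a planar obstacle is treated on an interval $(0,T)$, with piecewise constant absorptions, and a prescribed accuracy is reached with a thickness that grows like $\ln T$. On the other hand, it is shown in \cite{BKW} that a heterogeneity placed in a waveguide may produce instabilities.

In \cite{GLS,AGS} the time-harmonic PML is proved to be exponentially accurate at high frequency. In \cite{GLS} this accuracy is played against the exponential growth of the resolvent caused by trapping. The argument requires an absorption proportional to the frequency. For the layer in \eqref{pml} the absorption is fixed, and the reflection is not expected to decrease with the frequency, as is pointed out in \cite{GLS}. To our knowledge, the long-time stability problem for \eqref{pml} has remained open, even for a convex obstacle.

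We work in a cube and with the same total absorption $\alpha>0$ at the six faces:
\begin{equation}\label{sigma}
0\leq\sigma_j\in L^\infty(-L,L),\quad \sigma_j=0\hbox{ on }(-b,b),\quad \int_{-L}^0\sigma_j=\int_0^L\sigma_j=\alpha .
\end{equation}
The profiles are otherwise arbitrary. The number $e^{-2\alpha}$ is the reflection coefficient at normal incidence. In this setting we answer the question as follows.
\begin{itemize}
\item For every scatterer and every $\theta\in(0,1)$ there is $L_0$ such that, if $L\geq L_0$ and $\alpha\geq3/\theta$, then $\E(t)\leq C\E(0)$ and $\E(t)\to0$. The energy norm of $u^\sigma-u$ in $\Omega_{a'}$ is at most $Ce^{-2\theta\alpha}\E(0)^{1/2}$ for all times (Theorem \ref{tmain}).
\item For a nontrapping scatterer the same holds for every $L>b$ and all large $\alpha$, with an error $Ce^{-c\alpha}\E(0)^{1/2}$ (Theorem \ref{tnontrap}).
\item For every layer there is a smooth scatterer for which $\E(t)$ grows exponentially (Theorem \ref{tunstable}). Hence $L_0$ must depend on the scatterer.
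\end{itemize}

The starting point is an idea of Nicaise and Pignotti \cite{NP}, who build on \cite{NV}. For Maxwell's equations with memory, they impose no sign on the kernels. They obtain bounds uniform in time from passivity, a sign condition on the Laplace transform along the imaginary axis, and they obtain resolvent estimates from a quantitative form of that condition. We apply this idea to the response of the whole region that surrounds the scatterer. Free space is passive, its dissipation being the radiated power. We show that the wave reflected by the layer is controlled by a small fraction of this power, up to a defect of size $e^{-cL|\omega|}$ at frequency $\omega$. Only this defect has to compete with trapping.

Section \ref{swp} defines the solution of \eqref{pml} and reduces the problem to an equation in $Q_b$. Section \ref{sbox} gives bounds uniform in time in the absence of a scatterer. The passivity estimates are proved in section \ref{spass}, and section \ref{sstab} derives the main theorem from them. Section \ref{sex} treats nontrapping scatterers and constructs the unstable ones. An appendix collects some facts on Laplace transforms.

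We end with some notation. The $L^2$ norm and the corresponding operator norm are written $\|\cdot\|$, and functions are extended by zero when necessary. We set $\C_+=\{s\in\C:\Re s>0\}$ and denote by $\hat v$ the Laplace transform of $v$ in time. Suprema and limits in $t$ are essential ones. Unless stated otherwise, $X\lesssim Y$ means $X\leq CY$ with $C$ depending only on the scatterer and on $a,a',b$. A constant $C_\sigma$ may also depend on the layer.

\section{Well-posedness result}\label{swp}

The Laplace transform turns $\tilde\partial_j$ into $\gamma_j^{-1}\partial_j$, where $\gamma_j=1+\sigma_j/s$. With $\gamma=\gamma_1\gamma_2\gamma_3$, we are led to look for $U\in H^1_0(\Omega_L)$ such that
\begin{equation}\label{weak}
\mathfrak a_s(U,V):=\int_{\Omega_L}\gamma\Big(\sum_{j,k}A_{jk}\frac{\partial_jU}{\gamma_j}\frac{\partial_kV}{\gamma_k}+s^2\rho UV\Big)=\int_{\Omega_L}\gamma\rho fV
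\end{equation}
for all $V\in H^1_0(\Omega_L)$. Problem \eqref{pml} corresponds to $f=su_0+u_1$.

Outside $Q_b$ we have $A=I$ and $\rho=1$, while $\gamma-1$ and $\gamma\gamma_j^{-2}-1$ are $O(|s|^{-1})$. Hence, for large $\Re s$,
\[
\Re\big(\bar s\,\mathfrak a_s(U,\bar U)\big)\geq(\Re s-C_\sigma)\int_{\Omega_L}\big(|A^{1/2}\nabla U|^2+|s|^2\rho|U|^2\big).
\]
By the Lax--Milgram lemma, \eqref{weak} with $f=su_0+u_1$ has a unique solution in some right half-plane, and this solution is holomorphic and polynomially bounded in $s$. It is thus the Laplace transform of a unique causal distribution $u^\sigma$ with values in $H^1_0(\Omega_L)$, which we call the solution of \eqref{pml}. This argument does not exclude exponential growth.

Since $\mathfrak a_s$ is symmetric, we have the following principle for every $s\in\C_+$:
\begin{equation}\label{sym}
\hbox{if \eqref{weak} is solvable for all $f\in L^2(\Omega_L)$, then its solution is unique.}
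\end{equation}
Indeed, a solution $U_0$ of the homogeneous problem satisfies $\int\gamma\rho fU_0=\mathfrak a_s(U,U_0)=0$ for all $f$.

We first solve \eqref{weak} in the empty box, that is, for $\mathcal O=\emptyset$, $\rho=1$, $A=I$. We use the complex distance \cite{LS} and the method of images, which was applied to time-harmonic layers in \cite{LLW}. Let $\Sigma(x)\in\R^3$ have components $\int_0^{x_j}\sigma_j$. For $n\in\Z^3$ and $x,y\in Q_L$ put
\[
S_n={\rm diag}\big((-1)^{n_j}\big),\quad z_n=x-S_ny-2Ln,\quad \beta_n=\Sigma(x)-S_n\Sigma(y)-2\alpha n .
\]
Extend $\sigma_j$ to $\R$ by even reflections at the odd multiples of $L$. Then $\beta_{n,j}$ is the integral of $\sigma_j$ from $x_j-z_{n,j}$ to $x_j$, so that
\begin{equation}\label{zbeta}
z_{n,j}\beta_{n,j}\geq0,\qquad|\beta_n|\leq C_\sigma|z_n| .
\end{equation}
With the function $\Phi$ defined in \eqref{Phi} below, we set
\begin{equation}\label{G}
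G(s;x,y)=\sum_{n\in\Z^3}\det S_n\;\Phi(s;z_n,\beta_n),\quad G(s)f=\int_{Q_L}G(s;\cdot,y)\gamma(y)f(y)\,dy .
\end{equation}

\begin{lem}\label{lG}
For $s\in\C_+$ and $f\in L^2(Q_L)$, the function $G(s)f$ is the unique solution of \eqref{weak} in the empty box. For some integer $k$,
\[
\|G(s)f\|_{H^1(Q_L)}\leq C_\sigma(|s|+1/\Re s)^k\|f\| .
\]
\end{lem}
\begin{proof}
The function $\Phi$ depends on $(z,\beta)$ only through $sz+\beta$, whence
\begin{equation}\label{chain}
\gamma_j^{-1}\partial_{x_j}\big[\Phi(s;z_n,\beta_n)\big]=(\partial_{z_j}\Phi)(s;z_n,\beta_n).
\end{equation}
By \eqref{zbeta} and \eqref{Red}, the $n$-th term of \eqref{G} and its gradient are bounded by
\[
C_\sigma(|s|+1/\Re s)^k\big(|z_n|^{-1}+|z_n|^{-2}\big)e^{-|z_n|\Re s}.
\]
The cubes $Q_L+2Ln$ tile $\R^3$. Young's inequality therefore gives the estimate, with a larger $k$, and shows that $G(s)f$ is holomorphic in $\C_+$ with values in $H^1(Q_L)$.

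For real $s>0$, the bi-Lipschitz change of variables $x\mapsto x+\Sigma(x)/s$ has Jacobian $\gamma$. It transforms \eqref{weak} into the Dirichlet problem for $-\Delta+s^2$ in $Q_{L+\alpha/s}$, and \eqref{G} into the classical formula of images. Thus $G(s)f$ has zero trace and satisfies \eqref{weak} for $s>0$, and by analytic continuation for all $s\in\C_+$. Uniqueness follows from \eqref{sym}.
\end{proof}

Let now $y\in Q_b$ and $x\in Q_L$. Then $\beta_n=\Sigma(x)-2\alpha n$ does not depend on $y$. Moreover $|z_{n,j}|\geq(L-b)|n_j|$ and $|\beta_{n,j}|\geq\alpha|n_j|$, so that for $n\neq0$
\begin{equation}\label{geom}
\begin{array}{c}
(L-b)|n|\leq|z_n|\leq6L|n|,\qquad\alpha|n|\leq|\beta_n|\leq4\alpha|n|,\\[1mm]
z_n\cdot\beta_n\geq(L-b)\alpha|n|^2 .
\end{array}
\end{equation}
As operators on $L^2(Q_b)$, we may write
\[
G(s)=G_0(s)+K(s),
\]
where $G_0(s)$ has the free kernel $e^{-s|x-y|}/(4\pi|x-y|)$ and the reflection $K(s)$ collects the terms $n\neq0$. By \eqref{geom} and \eqref{Red}, the series defining $K(s;x,y)$ converges with all its derivatives for $x,y\in Q_b$, and it is holomorphic in $s$ near $\overline{\C_+}$. Each function $w=K(s)h$ solves
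\begin{equation}\label{helm}
(-\Delta+s^2)w=0\quad\hbox{in }Q_b .
\end{equation}

We bring in the scatterer by the usual cutoff construction of scattering theory \cite[Chapter 4]{DZ}. Let $P=-\rho^{-1}\ddiv(A\nabla\cdot)$ be the self-adjoint Dirichlet operator in $L^2(\Omega,\rho\,dx)$, and let $R(s)=(P+s^2)^{-1}$. Fix a real $\chi\in C_c^\infty(Q_b)$ equal to $1$ near $\overline{Q_{a'}}$, and put $\Gamma=[\Delta,\chi]$. For $f\in L^2(\Omega_b)$ and for $w\in L^2(Q_b)$ satisfying \eqref{helm}, define
\[
Zf=(1-\chi)f+\Gamma Rf,\qquad Ww=(1-\chi)w-R\Gamma w,\qquad Tw=Z\Gamma w,
\]
where the dependence on $s$ is understood. Since $(-\Delta+s^2)\big((1-\chi)Rf\big)=Zf$ and $(P+s^2)\big((1-\chi)w\big)=\Gamma w$, we have
\begin{equation}\label{ids}
\begin{array}{c}
G_0Zf=(1-\chi)Rf,\qquad(P+s^2)Ww=0\ \hbox{ in }\Omega_b,\\[1mm]
Ww=w-G_0Tw\ \hbox{ in }Q_b\setminus\supp\chi .
\end{array}
\end{equation}
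Thus $Ww$ is the total field produced by the incident field $w$. For the bilinear pairing with weight $\rho$, the operator $R$ is symmetric and $\Gamma$ is antisymmetric. Hence
\begin{equation}\label{dual}
\int_{\Omega_{a'}}\rho\,(Ww)\,\phi=\int_{Q_b}w\,Z\phi,\qquad\forall\phi\in L^2(\Omega_{a'}).
\end{equation}

\begin{lem}\label{lred}
Let $s\in\C_+$ and $f\in L^2(\Omega_b)$. If $h\in L^2(Q_b)$ satisfies
\begin{equation}\label{fixed}
h+T(s)K(s)h=Z(s)f,
\end{equation}
then \eqref{weak} has a solution equal to $Rf+WKh$ in $\Omega_b$.
\end{lem}
\begin{proof}
Put $w=Kh$. By \eqref{ids}, in $Q_b\setminus\supp\chi$ we have $Gh=G_0Zf-G_0Tw+w=Rf+Ww$. We may therefore define $U$ as $Rf+Ww$ in $\Omega_b$ and as $Gh$ in $Q_L\setminus\supp\chi$. In the first region $(P+s^2)U=f$. In the second one $U$ satisfies the equation with right-hand side $h$, and $h=Z(f-\Gamma w)=f$ there.
\end{proof}

\section{Boundedness in the empty box}\label{sbox}

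For an open set $X\subset Q_L$, let $\Y(X)$ be the Banach space of those $g\in L^\infty(0,\infty;L^2(X))$ that tend to zero as $t\to\infty$. Let $\Y^1(X)$ be the space of $v$ such that $v$, $v_t$ and $\tilde\partial_jv$, $j=1,2,3$, belong to $\Y(X)$, with the sum of their norms.

\begin{lem}\label{lbox}
There are $c,C>0$, depending only on $a',b,L$, such that the following holds for $\alpha\geq1$ and $g\in\Y(Q_b)$.

(i) $K(s)\hat g$ is the transform of some $v$ with $\|v\|_{\Y^1(Q_b)}\leq Ce^{-c\alpha}\|g\|_\Y$.

(ii) If $g$ vanishes outside $Q_{a'}$, then $G(s)\hat g$ is the transform of some $v$ with $\|v\|_{\Y^1(Q_L)}\leq C\|g\|_\Y$.
\end{lem}
\begin{proof}
In this proof constants depend only on $a',b,L$. We estimate the $n$-th term of \eqref{G} for $x\in Q_L$, and we write $z=z_n$, $\beta=\beta_n$, $r=|z|$ and $\xi=z/r$. By \eqref{chain}, the kernels to consider are $\Phi$, $s\Phi$ and $\partial_{z_j}\Phi$.

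The term $n=0$ occurs only in (ii). At points where $\Sigma(x)=0$, the three kernels are those of the free wave equation. By Huygens' principle the result depends only on the values of $g$ in $[t-4L,t]$, and the energy inequality gives both the bound and the decay. If $\Sigma(x)\neq0$, then $|z_j|\geq b-a'$ for every $j$ with $\beta_j\neq0$. Together with \eqref{geom}, this shows that in all remaining cases
\begin{equation}\label{cone}
c(1+|n|)\leq r\leq C(1+|n|),\qquad\beta\cdot\xi\geq c|\beta|>0,\qquad|\beta|\geq\alpha|n| .
\end{equation}

We use formula \eqref{Phitime}, in which $mr=\beta\cdot\xi$. Integrating by parts in $t$ for $s\Phi$, and differentiating in $z$ for $\partial_{z_j}\Phi$, we see that each kernel has the form
\begin{equation}\label{three}
\frac{s\,e^{-sr}}{4\pi r}\,\Phi_1(\xi,\beta)+e^{-sr}\Phi_2(z,\beta)+\int_r^\infty e^{-st}\Phi_3(t,z,\beta)\,dt,
\end{equation}
where $\Phi_1$ is $0$, $e^{-\beta\cdot\xi}$ or $-\xi_je^{-\beta\cdot\xi}$. Put $\mu=|\beta|/r$. By \eqref{cone} we have $c\mu\leq m\leq\mu$, $\nu\leq\mu$, $|\nabla_zm|\leq C\mu$ and $|\nabla_z\nu^2|\leq C\mu^2$. All derivatives of $y\mapsto J_0(\sqrt y)$ are bounded on $[0,\infty)$. Hence, for $t\geq r\geq c$, the function $q$ of \eqref{Phitime} satisfies
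\[
|q_t|+|q_{tt}|+|\nabla_zq_t|\leq C\mu(1+\mu t)^3e^{-mt}.
\]
Now $\mu t\geq|\beta|$, and $\mu$ is comparable to $\mu_x=|\beta|/(1+|n|)$, which does not depend on $y$. Therefore
\[
|\Phi_2|\leq Ce^{-c\alpha|n|},\qquad|\Phi_3|\leq Ce^{-c\alpha|n|}\mu_xe^{-c\mu_xt}.
\]

The third term of \eqref{three} contributes at the point $(x,t)$ at most
\begin{equation}\label{tail}
Ce^{-c\alpha|n|}\int_0^t\mu_xe^{-c\mu_x\tau}\|g(t-\tau)\|_{L^1}\,d\tau\leq Ce^{-c\alpha|n|}\|g\|_\Y .
\end{equation}
Define $g_n$ by $g_n(S_ny+2Ln,t)=g(y,t)$. The second term contributes at most $Ce^{-c\alpha|n|}\int|g_n(x-z,t-|z|)|\,dz$, where $z$ ranges over $Q_{2L}-2Ln$. By Minkowski's inequality, its norm in $L^2(Q_L)$ is at most $Ce^{-c\alpha|n|}\|g\|_\Y$.

For the first term, we multiply $\Phi_1$ by smooth cutoffs in $|\xi|$ and in $\xi\cdot\beta/|\beta|$. This gives a function of $\xi\in\R^3$, supported in $|\xi|<2$, that agrees with $\Phi_1$ on the unit vectors satisfying \eqref{cone}, and whose derivatives up to order $5$ are $O(e^{-c|\beta|})$. Expanding it in a Fourier series on $(-\pi,\pi)^3$, we may replace $\Phi_1$ by
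\[
\sum_{k\in\Z^3}c_k(\beta)e^{ik\cdot\xi},\qquad|c_k(\beta)|\leq C(1+|k|)^{-5}e^{-c\alpha|n|}.
\]
The coefficients depend on $x$ only. The amplitude $e^{ik\cdot\xi}$ produces the function
\[
\int_0^t\big[\partial_r(rM_r)\big]g_n(t-r)\,dr,\qquad M_r\phi(x)=\frac1{4\pi}\int_{\Sp}e^{ik\cdot\xi}\phi(x-r\xi)\,d\xi .
\]
The operator $M_r$ is the Fourier multiplier with symbol $\eta\mapsto\Theta(k-r\eta)$, where $\Theta(\eta)=\sin|\eta|/|\eta|$. Since $|\nabla\Theta(\eta)|\leq C(1+|\eta|)^{-1}$, the operator $\partial_r(rM_r)$ has norm at most $C(1+|k|)$ in $L^2(\R^3)$. Only the radii $r\leq C(1+|n|)$ contribute in $Q_L$. Summing over $k$, we bound the first term by $C(1+|n|)e^{-c\alpha|n|}\|g\|_\Y$.

Summation over $n$ gives the two estimates. If $g$ vanishes for large $t$, then so do the first two contributions for each $n$, while the left-hand side of \eqref{tail} is $O(1/t)$ uniformly in $x$. Such $g$ are dense in $\Y$, and the decay at infinity follows.
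\end{proof}

\section{Passivity estimates}\label{spass}

The only quantitative information that we need on the scatterer is the following theorem of Burq \cite{Burq}; see also \cite{Vodev}, where the coefficient $\rho$ is included.

\begin{thm}[Burq]\label{tburq}
The operator $R(s):L^2(\Omega_b)\to H^2(\Omega_b)$ extends continuously from $\C_+$ to $\overline{\C_+}$, and its norm is at most $Ce^{C|s|}$ there.
\end{thm}

For bounded $s$ this is the classical absence of poles on $i\R$. It follows from Rellich's theorem if $s\neq0$. At $s=0$ it holds because, in dimension three, a solution of $PU=0$ that vanishes on $\partial\Omega$ and at infinity is zero.

The identities \eqref{ids} and \eqref{dual} extend to $\overline{\C_+}$ by continuity. Let $\|f\|_{(k)}$ be the norm of $(1+P)^{k/2}f$ in $L^2(\Omega,\rho\,dx)$. There are $C_0\geq1$ and $\Lambda>0$, independent of the layer, such that
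\begin{equation}\label{expo}
\begin{array}{c}
\|Tw\|+\|Ww\|_{H^1(\Omega_{a'})}\leq C_0e^{\Lambda|s|}\|w\|,\\[1mm]
\|Zf\|\leq C_0e^{\Lambda|s|}\|f\|_{(-1)},
\end{array}
\end{equation}
for $s\in\overline{\C_+}$, $w$ as in \eqref{helm} and $f\in L^2(\Omega_{a'})$. The first bound follows from Theorem \ref{tburq} and Caccioppoli's inequality $\|\Gamma w\|\lesssim(1+|s|)\|w\|$. For the second one, the same inequality gives $\|Zf\|=\|\Gamma Rf\|\lesssim(1+|s|)\|Rf\|_{L^2(\Omega_b)}$. The last norm is estimated by duality, since $|\int\rho\,(Rf)\phi|\leq\|f\|_{(-1)}\|\chi R\phi\|_{(1)}$ for $\phi\in L^2(\Omega_b)$.

In the rest of this section $s=i\omega$ with $\omega\in\R$. For $h\in L^2(Q_b)$ let
\begin{equation}\label{N}
\cN(h)^2=\Big|\Im\int_{Q_b}(G_0h)\,\bar h\Big|=\frac{|\omega|}{16\pi^2}\int_{\Sp}\Big|\int_{Q_b}e^{i\omega\xi\cdot y}h(y)\,dy\Big|^2d\xi .
\end{equation}
The second equality comes from
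\begin{equation}\label{sinc}
\frac{\sin(\omega|z|)}{4\pi|z|}=\frac{\omega}{16\pi^2}\int_{\Sp}e^{i\omega\xi\cdot z}\,d\xi .
\end{equation}
The passivity of free space is the identity $\Re\big(i\omega\int(G_0h)\bar h\big)=|\omega|\,\cN(h)^2$. As $\cN$ does not control the $L^2$ norm, we add a small multiple of the latter. With $C_1=(1+b^3)^{1/2}$, we set
\[
\kappa=\frac{e^{-(\Lambda+1)|\omega|}}{C_0C_1},\qquad\tn h^2=\cN(h)^2+\kappa^2\|h\|^2,\qquad\tn w_*=\sup_{h\neq0}\frac{|\int_{Q_b}wh|}{\tn h}.
\]
These norms depend on $\omega$, but not on the layer. By \eqref{N}, they satisfy $\tn{\bar h}=\tn h$ and
\begin{equation}\label{equiv}
\kappa\|h\|\leq\tn h\leq C_1e^{|\omega|}\|h\|,\qquad\|w\|\leq C_1e^{|\omega|}\tn w_* .
\end{equation}
The first lemma shows that trapping is invisible in these norms.

\begin{lem}\label{lscat}
(i) If $w\in L^2(Q_b)$ satisfies \eqref{helm}, then $\tn{Tw}\leq2\tn w_*$.

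(ii) For $k\in\{-1,0,1\}$ and $f\in L^2(\Omega_{a'})$, with $f\in H^1_0(\Omega)$ if $k=1$,
\[
\int_\R(1+|\omega|)^{2k+1}\tn{Z(i\omega)f}^2\,d\omega\lesssim\|f\|_{(k)}^2 .
\]
\end{lem}
\begin{proof}
Suppose that $(P-\omega^2)U=f$ in $\Omega_b$ with $U=0$ on $\partial\Omega$, and that $(-\Delta-\omega^2)V=h$ in $Q_b$. Suppose also that $f$, $h$ and $U-V$ vanish outside $\supp\chi$. By Green's formula on a cube between $\supp\chi$ and $Q_b$,
\begin{equation}\label{flux}
\Im\int\rho f\,\bar U=\Im\int h\,\bar V,
\end{equation}
because both sides are equal to the same boundary flux.

(i) By \eqref{ids} we may take $U=Ww$, $f=0$, $V=w-G_0Tw$ and $h=-Tw$. This gives
\[
\cN(Tw)^2\leq\Big|\int w\,\overline{Tw}\Big|\leq\tn w_*\tn{Tw}.
\]
By \eqref{expo}, \eqref{equiv} and the choice of $\kappa$, we have $\kappa\|Tw\|\leq\tn w_*$. Thus also $\kappa^2\|Tw\|^2\leq\tn w_*\tn{Tw}$, and we add the two inequalities.

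(ii) Taking $U=Rf$, $V=G_0Zf$ and $h=Zf$ in \eqref{flux}, we get the optical theorem $\cN(Zf)^2=|\Im\int\rho\,(Rf)\bar f|$. By Stone's formula, this is $\pi$ times the density at $\omega^2$ of the spectral measure of $P$ associated with $f$. Hence
\[
\int_{|\omega|\geq1}(1+\omega^2)^k|\omega|\,\cN(Zf)^2\,d\omega\leq\pi\|f\|_{(k)}^2 .
\]
The range $|\omega|\leq1$ is controlled by \eqref{expo} and \eqref{equiv}. Finally, $\kappa\|Zf\|\leq e^{-|\omega|}\|f\|_{(-1)}$ for all $\omega$.
\end{proof}

The next lemma is the main estimate on the layer.

\begin{lem}\label{llayer}
Let $\theta\in(0,1)$, $\alpha\geq3/\theta$ and
\[
L\geq L_1:=\max\Big\{4b^3C_0^2C_1^2,\ \frac{12(12b+\Lambda+1)}{1-\theta}\Big\}.
\]
Then, with $\varepsilon=54e^{-2\theta\alpha}<1/4$,
\[
\tn{K(i\omega)h}_*\leq\varepsilon\tn h,\qquad\forall\omega\in\R,\ h\in L^2(Q_b).
\]
\end{lem}
\begin{proof}
We write each image as a superposition of propagating plane waves plus a remainder, in the spirit of \cite{Rok}. The cutoff is built by repeated averaging, as in \cite[\S1.3]{Hor}.

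Since $K(0)=0$, we may assume $\omega\neq0$. Fix $n\neq0$ and $x,y\in Q_b$, and put $\zeta=x-S_ny$, so that $|\zeta|\leq4b\leq L/2$. We use Lemma \ref{lplane} and its notation. Here $\Re\lambda=2\alpha|n|$, $|\lambda|\geq2L|\omega|$ and $p\leq8b|\omega|$. We have
\[
\Phi(i\omega;z_n,\beta_n)=\frac{i\omega}{4\pi}F(1),\qquad F(t)=e^{-\lambda t}\cI\varphi(t),\qquad F'(t)=-e^{-\lambda t}\varphi(t).
\]
Let $N$ be the integer part of $(1-\theta)|\lambda|/12$. If $N\geq1$, put $\ell=(1-\theta)/N$ and let $\mathfrak m$ be the law of $\theta+t_1+\dots+t_N$, where the $t_i$ are independent and uniform on $[0,\ell]$. If $N=0$, let $\mathfrak m$ be the Dirac mass at $\theta$. In both cases $\mathfrak m$ is a probability measure on $[\theta,1]$ that does not depend on $x,y$, and
\begin{equation}\label{split}
F(1)=-\int_\theta^1\mathfrak m([\theta,t])\,e^{-\lambda t}\varphi(t)\,dt+\int F\,d\mathfrak m .
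\end{equation}

For $t\in[\theta,1]$ the circle $\mathcal C_t$ lies on $\Sp$. The first term of \eqref{split} therefore contributes to $\Phi$ a kernel
\[
\frac{i\omega}{8\pi^2}\int_{\Sp}H(\xi)\,e^{i\omega\xi\cdot x}e^{-i\omega S_n\xi\cdot y}\,d\xi,\qquad|H|\leq e^{-2\theta\alpha|n|},
\]
with $H$ independent of $x,y$. By \eqref{N} and the Cauchy--Schwarz inequality, its integral against $g(x)h(y)$ is bounded by $2e^{-2\theta\alpha|n|}\cN(g)\cN(h)$.

We turn to the second term. For $\psi$ entire with $\|\psi\|_p<\infty$, \eqref{Iprop} gives
\[
\frac1\ell\int_0^\ell e^{-\lambda(t+\tau)}\psi(t+\tau)\,d\tau=e^{-\lambda t}\tilde\psi(t),\qquad\tilde\psi(t)=\frac{\cI\psi(t)-e^{-\lambda\ell}\cI\psi(t+\ell)}{\ell}.
\]
Since $|\lambda|\ell\geq12$, we have $\|\tilde\psi\|_p\leq4e^{p\ell}(|\lambda|\ell)^{-1}\|\psi\|_p\leq\frac13e^{p\ell}\|\psi\|_p$. We apply this $N$ times, starting from $\|\cI\varphi\|_p\leq2e^p/|\lambda|$, and we evaluate at $t=\theta$. This yields
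\[
\Big|\int F\,d\mathfrak m\Big|\leq\frac{2}{|\lambda|}3^{-N}e^{3p}e^{-2\theta\alpha|n|}\leq\frac6{|\lambda|}e^{3p-(1-\theta)|\lambda|/12}e^{-2\theta\alpha|n|}.
\]
As $L\geq L_1$, the corresponding part of $\Phi$ is bounded by
\[
\frac1Le^{(24b-(1-\theta)L/6)|\omega|}e^{-2\theta\alpha|n|}\leq\frac{\kappa^2}{4b^3}e^{-2\theta\alpha|n|}.
\]
Its integral against $g(x)h(y)$ is thus at most $2e^{-2\theta\alpha|n|}\kappa^2\|g\|\|h\|$.

Altogether, $|\int(Kh)g|\leq2\sum_{n\neq0}e^{-2\theta\alpha|n|}\,\tn g\,\tn h$. Since $2\theta\alpha\geq6$, the sum is at most $\sum_{k\geq1}(24k^2+2)e^{-2\theta\alpha k}\leq27e^{-2\theta\alpha}$.
\end{proof}

\begin{rk}{\rm
Lemma \ref{llayer} implies
\[
\Re\Big(i\omega\int_{Q_b}(G(i\omega)h)\,\bar h\Big)\geq|\omega|\big((1-\varepsilon)\cN(h)^2-\varepsilon\kappa^2\|h\|^2\big).
\]
This is the counterpart of the quantitative passivity condition of \cite{NP}. The negative term cannot be removed, and it causes the instability of section \ref{sunst}.}
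\end{rk}

\section{Stability results}\label{sstab}

We say that the layer is {\em stable} for a given scatterer if the two following properties hold.
\begin{itemize}
\item[(S1)] For all $s\in\C_+$ and $f\in L^2(\Omega_L)$, problem \eqref{weak} has a unique solution, and $\|U\|_{H^1(\Omega_L)}\leq C_\sigma(|s|+1/\Re s)^k\|f\|$ for some fixed $k$.
\item[(S2)] There is $C$ such that, for all data $(u_0,u_1)$ as in the introduction, $\sup_{t\geq0}\E(t)\leq C\E(0)$ and $\lim_{t\to\infty}\E(t)=0$.
\end{itemize}
Property (S1) excludes exponential growth even for sources located inside the layer.

We first solve \eqref{fixed} in the closed half-plane.

\begin{lem}\label{linv}
For $\theta\in(0,1)$ there is $L_0\geq\max\{L_1,3\Lambda+3\}$ with the following property. If $L\geq L_0$ and $\alpha\geq3/\theta$, then $I+T(s)K(s)$ is invertible in $L^2(Q_b)$ for all $s\in\overline{\C_+}$, and
\[
\|(I+TK)^{-1}\|\lesssim e^{(\Lambda+2)|\Im s|}.
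\]
For $s\in i\R$ we also have $\tn{(I+TK)^{-1}h}\leq2\tn h$.
\end{lem}
\begin{proof}
Let $x,y\in Q_b$ and $n\neq0$. Since $|x-S_ny|\leq L/2$, we have $|z_n|\geq L|n|$ and $z_n\cdot\beta_n\geq\alpha|n||z_n|$. By \eqref{Red}, $\Re d\geq L\Re s+3|n|$, and therefore
\begin{equation}\label{Kcrude}
\|K(s)\|\lesssim|s|e^{-L\Re s},\qquad\forall s\in\overline{\C_+}.
\end{equation}
The operator $M=TK=Z\Gamma K$ is holomorphic in $\C_+$ and continuous on $\overline{\C_+}$, and $\|M(s)\|\lesssim|s|e^{\Lambda|s|-L\Re s}$. We choose $L_0$ so large that $\|M(s)\|\leq1/2$ for all real $s\geq0$.

On the imaginary axis, Lemmas \ref{lscat} and \ref{llayer} give $\tn{Mh}\leq2\varepsilon\tn h\leq\frac12\tn h$. This proves the last assertion. By \eqref{equiv}, it also gives
\[
\|M(s)^k\|\leq C_0C_1^2\,2^{-k}e^{(\Lambda+2)|\Im s|},\qquad k\geq0,
\]
for $s\in i\R$. The same bound holds for $s\geq0$, hence on $\overline{\C_+}$ by Lemma \ref{lPL}(i). The Neumann series therefore converges.
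\end{proof}

\begin{lem}\label{lerr}
Let $L\geq L_0$ and $\alpha\geq3/\theta$. Then the following property holds with $\varepsilon'\lesssim e^{-2\theta\alpha}$.
\begin{itemize}
\item[{\rm(E)}] For all data $(u_0,u_1)$ there is $v\in\Y^1(\Omega_{a'})$, with $\|v\|_{\Y^1}\leq\varepsilon'\E(0)^{1/2}$, such that for every $s\in\C_+$ problem \eqref{weak} with $f=su_0+u_1$ has a solution equal to $\hat u+\hat v$ in $\Omega_{a'}$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemmas \ref{lred} and \ref{linv}, there is a solution equal to $\hat u+V$ in $\Omega_{a'}$, where
\[
V(s)=WK(I+TK)^{-1}Zf .
\]
The function $F=(sV,V,\nabla V)$, with values in $L^2(\Omega_{a'})^5$, is holomorphic in $\C_+$ and continuous on $\overline{\C_+}$. From \eqref{expo}, \eqref{Kcrude} and $L\geq3\Lambda+3$ we get
\begin{equation}\label{Fgrowth}
\|F(s)\|\lesssim e^{(3\Lambda+3)|\Im s|}\E(0)^{1/2}.
\end{equation}

Let $\Psi=(\psi_0,\psi_1,\psi)\in C_c^\infty(\Omega_{a'})^5$, and put $\phi_0=\psi_0/\rho$ and $\phi_1=(\psi_1-\ddiv\psi)/\rho$. Then $\int F\cdot\Psi=\int\rho V(s\phi_0+\phi_1)$ and $\|\phi_0\|_{(0)}+\|\phi_1\|_{(-1)}\lesssim\|\Psi\|$. For $s=i\omega$, identity \eqref{dual} and Lemmas \ref{llayer} and \ref{linv} give
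\[
\Big|\int F(i\omega)\cdot\Psi\Big|\leq2\varepsilon\,\tn{Zf}\,\big(|\omega|\,\tn{Z\phi_0}+\tn{Z\phi_1}\big).
\]
We apply the Cauchy--Schwarz inequality and Lemma \ref{lscat}(ii), with $k=0$ for $\phi_0$ and $k=-1$ for $\phi_1$. For every measurable $B\subset\R$ we obtain
\begin{equation}\label{L1}
\int_B\Big|\int F(i\omega)\cdot\Psi\Big|\,d\omega\lesssim\varepsilon\|\Psi\|\Big(\int_B(1+|\omega|)\tn{Zf}^2d\omega\Big)^{1/2}.
\end{equation}
By the same lemma, with $k=1$ for $u_0$ and $k=0$ for $u_1$, and by Poincar\'e's inequality,
\[
\int_\R(1+|\omega|)\tn{Zf}^2d\omega\lesssim\E(0).
\]

The functions $t\mapsto\frac1{2\pi}\int_{-N}^Ne^{i\omega t}F(i\omega)\,d\omega$ are continuous and tend to zero at infinity, by the Riemann--Lebesgue lemma. By \eqref{L1} they converge in $L^2(\Omega_{a'})^5$ as $N\to\infty$, uniformly in $t$. Their limit has norm $\lesssim\varepsilon\E(0)^{1/2}$ for every $t$. By \eqref{Fgrowth} and Lemma \ref{lPL}(ii), applied to $\int F\cdot\Psi$, this limit vanishes for $t\leq0$ and has Laplace transform $F$. It is therefore of the form $(v_t,v,\nabla v)$ with $\hat v=V$.
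\end{proof}

It remains to pass from $\Omega_{a'}$ to the whole computational domain.

\begin{lem}\label{lglobal}
If $\alpha\geq1$ and {\rm(E)} holds, then the layer is stable and $u^\sigma=u+v$ in $\Omega_{a'}$. The constant in {\rm(S2)} depends on the layer only through $L$ and an upper bound for $\varepsilon'$.
\end{lem}
\begin{proof}
Let $\chi_1\in C_c^\infty(Q_a)$ be equal to $1$ near $\overline{\mathcal O}$ and near the supports of $\rho-1$ and $A-I$. Fix $s\in\C_+$ and $f\in L^2(\Omega_L)$. The function $(1-\chi_1)G(s)f$ solves \eqref{weak} with right-hand side $f-f_1$, where
\[
f_1=\chi_1f-[\Delta,\chi_1]G(s)f
\]
is supported in $Q_a$. By (E), applied to the data $(0,f_1)$, the problem with right-hand side $f_1$ is solvable as well. Thus \eqref{weak} is always solvable, and its solution is unique by \eqref{sym}. In particular, the solution $U(s)$ given by (E) extends $\hat u^\sigma$.

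Conservation of energy, Hardy's inequality and the decay of the local energy \cite{Burq} show that $u\in\Y^1(\Omega_{a'})$, with norm $\lesssim\E(0)^{1/2}$. Let $\chi_0\in C_c^\infty(Q_{a'})$ be equal to $1$ near $\overline{Q_a}$, and put $g=[\Delta,\chi_0](u+v)\in\Y(Q_{a'})$. By the uniqueness in Lemma \ref{lG}, we have $(1-\chi_0)U=G(s)\hat g$. Lemma \ref{lbox}(ii) now shows that $u^\sigma\in\Y^1(\Omega_L)$, with norm at most $C\E(0)^{1/2}$. This is (S2).

Taking the Laplace transform, we find $\|U(s)\|_{H^1}\leq C_\sigma(1+|s|^{-1})(\Re s)^{-1}\E(0)^{1/2}$. Applied to the data $(0,f_1)$ and combined with Lemma \ref{lG}, this gives the estimate in (S1).
\end{proof}

Lemmas \ref{lerr} and \ref{lglobal} prove our main result.

\begin{thm}\label{tmain}
For every scatterer and every $\theta\in(0,1)$ there is $L_0>b$ such that every layer satisfying \eqref{sigma} with $L\geq L_0$ and $\alpha\geq3/\theta$ is stable. Moreover,
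\[
\sup_{t\geq0}\Big(\|(u^\sigma-u)(t)\|_{H^1(\Omega_{a'})}+\|(u^\sigma_t-u_t)(t)\|_{L^2(\Omega_{a'})}\Big)\leq Ce^{-2\theta\alpha}\,\E(0)^{1/2},
\]
where $C$ depends only on the scatterer and on $a,a',b$. The constant in {\rm(S2)} depends in addition on $L$, but neither on $\alpha$ nor on the profiles.
\end{thm}

\section{Stable and unstable examples}\label{sex}

\subsection{Nontrapping scatterers}

Assume that the solutions of \eqref{wave} with data vanishing outside $Q_b$ satisfy
\begin{equation}\label{led}
\|u(t)\|_{H^1(\Omega_b)}+\|u_t(t)\|_{L^2(\Omega_b)}\leq Ce^{-ct}\big(\|\nabla u_0\|+\|u_1\|\big),\qquad\forall t\geq0 .
\end{equation}
This holds for a star-shaped obstacle in a homogeneous medium \cite{LMP}, and more generally for nontrapping scatterers \cite{MS,Vai}. In this case the layer may be arbitrarily thin.

\begin{thm}\label{tnontrap}
Assume \eqref{led} and let $L>b$. There are $\alpha_0,c,C>0$, independent of the profiles, such that every layer satisfying \eqref{sigma} with $\alpha\geq\alpha_0$ is stable, and
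\[
\|u^\sigma-u\|_{\Y^1(\Omega_{a'})}\leq Ce^{-c\alpha}\E(0)^{1/2}.
\]
\end{thm}
\begin{proof}
Let $\mathcal R$ and $\mathcal K$ be the causal convolutions in time with symbols $R(s)$ and $K(s)$. By Duhamel's formula and \eqref{led}, $\mathcal R$ is bounded from $\Y(\Omega_b)$ to $\Y^1(\Omega_b)$. The operator $\Gamma$ is bounded from $\Y^1$ to $\Y$. By Lemma \ref{lbox}(i), the operator $\mathcal M=(1-\chi+\Gamma\mathcal R)\Gamma\mathcal K$ has norm at most $Ce^{-c\alpha}$ in $\Y(Q_b)$, which is less than $1/2$ for large $\alpha$.

Put $h=(I+\mathcal M)^{-1}\Gamma u$. For every $s\in\C_+$, its transform solves \eqref{fixed} with $f=su_0+u_1$. By Lemma \ref{lred}, property (E) holds with $v=-\mathcal R\Gamma\mathcal Kh$ and $\varepsilon'=Ce^{-c\alpha}$. We conclude by Lemma \ref{lglobal}.
\end{proof}

\subsection{An unstable scatterer for every layer}\label{sunst}

We now fix any layer satisfying \eqref{sigma}. We show that at low frequency it supplies energy to multipoles of high odd order, and we then tune a small resonator to such a multipole.

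Let $P_l$ be the Legendre polynomial of degree $l$. For $n\neq0$, let $P_{l,n}(t)$ be the mean of $P_l(\xi\cdot S_n\xi)$ over the circle $\mathcal C_t$ of Lemma \ref{lplane}. It is a polynomial in $t$. We set
\[
\Xi_l(\omega)=\sum_{n\neq0}\det S_n\int_1^\infty e^{-2(\alpha+i\omega L)|n|t}P_{l,n}(t)\,dt .
\]

\begin{lem}\label{lXi}
There are $l\geq1$ and $\omega>0$ such that $\Re\,\Xi_l(\omega)>1$.
\end{lem}
\begin{proof}
For $t\geq1$ and $\xi\in\mathcal C_t$ we have $|\xi\cdot S_n\xi|\leq\sum_j|\xi_j|^2=2t^2-1$. Laplace's integral for $P_l$ gives $|P_l(z)|\leq(2|z|+1)^l$, so that $|P_{l,n}(t)|\leq(2t)^{2l}$. The $n$-th term of the series is therefore bounded by $4^l(2l)!\,(2\alpha|n|)^{-2l-1}$. In particular $\Xi_l$ is continuous for $l\geq2$.

If $|n|=1$, then $\det S_n=-1$ and $\xi\cdot S_n\xi=1-2t^2$. The zeros of $P_l$ lie in $(-1,1)$ and its leading coefficient is $2^{-l}\binom{2l}l$. Hence, for odd $l$ and $t\geq1$,
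\[
\det S_n\,P_{l,n}(t)=P_l(2t^2-1)\geq\binom{2l}{l}(t^2-1)^l\geq\frac{4^l}{2l+1}(t-1)^{2l}.
\]
It follows that
\[
\Re\,\Xi_l(0)\geq\frac{4^l(2l)!}{(2\alpha)^{2l+1}}\Big(\frac{6e^{-2\alpha}}{2l+1}-\sum_{|n|>1}|n|^{-2l-1}\Big).
\]
The last sum is $O(2^{-l})$, so the right-hand side tends to $+\infty$. We choose $l$ odd and large, and then $\omega>0$ small.
\end{proof}

\begin{thm}\label{tunstable}
Let $L>b$ and $\alpha>0$, let the profiles satisfy \eqref{sigma}, and let $0<\delta_0<a$. There is a radial $\rho\in C^\infty(\R^3)$, with $\rho\geq1$ and $\rho(x)=1$ for $|x|\geq\delta_0$, such that the following holds for $\mathcal O=\emptyset$ and $A=I$. For some $s_1\in\C_+$, problem \eqref{weak} with $f=0$ has a nonzero solution. Moreover, for $u_0=0$ and some $u_1\in C_c^\infty(Q_a)$,
\[
\limsup_{t\to\infty}t^{-1}\ln\E(t)\geq2\Re s_1>0 .
\]
\end{thm}
\begin{proof}
Fix $l$ and $\omega$ as in Lemma \ref{lXi}. In this proof constants may depend on the layer, on $l$ and on $\omega$.

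{\em Step 1: a group of eigenvalues.} For small $\delta>0$, let $B_\delta(s)$ be the operator on $L^2(\Sp)$ with kernel $\delta G(s;\delta X,\delta Y)$. Then $B_\delta(s)=D(\delta s)+\delta K_\delta(s)$, where $D(\delta s)$ has kernel $e^{-\delta s|X-Y|}/(4\pi|X-Y|)$ and $K_\delta(s)$ has kernel $K(s;\delta X,\delta Y)$.

The operator $D(\delta s)$ acts as a scalar on the spherical harmonics of each degree $j$, and for $D(0)$ this scalar is $1/(2j+1)$. Let $\Pi$ be the orthogonal projection onto the harmonics of degree $l$. Let $\mathbb D\subset\{|\arg z|<\pi/8\}$ be a closed disc centered at $1/(2l+1)$ that contains no other point of the spectrum of $D(0)$. We have $B_\delta(s)=D(0)+O(\delta)$ uniformly for $s\in\overline{\C_+}$ with $|s|=\omega$. Hence, for small $\delta$, the operator $B_\delta(s)$ has exactly $2l+1$ eigenvalues in $\mathbb D$, counted with multiplicity. They stay away from $\partial\mathbb D$ and depend continuously on $s$. We claim that for $s=i\omega$ their sum is
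\begin{equation}\label{sum}
\tr\big(\Pi D(i\delta\omega)\big)+\delta\tr(\Pi K_\delta)+O(\delta^{2l+2}).
\end{equation}

The kernel $K$ is smooth, so $K_\delta$ is of trace class. Since $\Pi$ annihilates polynomials of degree less than $l$, Taylor's formula gives $\|\Pi K_\delta\|+\|K_\delta\Pi\|=O(\delta^l)$. The sum of the eigenvalues is the trace of
\[
\frac1{2\pi i}\int_{\partial\mathbb D}z(z-B_\delta)^{-1}dz=\sum_{k\geq0}\frac{\delta^k}{2\pi i}\int_{\partial\mathbb D}z\,E(z)\big(K_\delta E(z)\big)^kdz,
\]
where $E(z)=(z-D(i\delta\omega))^{-1}$. We have $E(z)=(z-\tau_l)^{-1}\Pi+E_1(z)$, where $\tau_l$ is the scalar associated with degree $l$, $E_1$ is holomorphic on $\mathbb D$, and $\Pi E_1=E_1\Pi=0$. The terms $k=0$ and $k=1$ give the first two terms of \eqref{sum}.

For $k\geq2$ we insert this decomposition in $\tr\big(E^2K_\delta(EK_\delta)^{k-1}\big)$. The product that contains only $E_1$ is holomorphic and has zero integral. Each of the other $2^k-1$ products contains, up to a cyclic permutation, the factor $K_\delta\Pi K_\delta$. This factor has rank at most $2l+1$ and norm $O(\delta^{2l})$. The $k$-th term is thus bounded by $(C\delta)^k\delta^{2l}$, which proves \eqref{sum}.

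{\em Step 2: crossing the imaginary axis.} Let $j_l$ be the spherical Bessel function. The expansion of a plane wave in spherical harmonics shows the following for $\xi,\xi'\in\Sp$: the operator with kernel $e^{i\delta\omega(\xi\cdot X-\xi'\cdot Y)}$, composed with $\Pi$, has trace
\[
4\pi(2l+1)j_l(\delta\omega)^2P_l(\xi\cdot\xi').
\]
With \eqref{sinc}, this gives $\Im\tr(\Pi D(i\delta\omega))=-(2l+1)\delta\omega\,j_l(\delta\omega)^2$.

Next we take $\xi'=S_n\xi$ and average over $\mathcal C_t$. The resulting identity holds for $t\in[-1,1]$, and so for all complex $t$, since both sides are entire. For a polynomial $\psi$ we have $e^{-\lambda}\cI\psi(1)=\int_1^\infty e^{-\lambda t}\psi(t)\,dt$. Lemma \ref{lplane} therefore yields
\[
\delta\tr(\Pi K_\delta)=i(2l+1)\delta\omega\,j_l(\delta\omega)^2\,\Xi_l(\omega).
\]
The imaginary part of \eqref{sum} is consequently
\[
(2l+1)\delta\omega\,j_l(\delta\omega)^2\big(\Re\,\Xi_l(\omega)-1\big)+O(\delta^{2l+2}).
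\]
The first term is positive and of exact order $\delta^{2l+1}$. We fix $\delta<\delta_0/2$ so small that the whole expression is positive. Then $B_\delta(i\omega)$ has an eigenvalue in $\mathbb D$ with positive argument.

For $\phi\in[0,\pi/8]$, let $s=i\omega e^{-i\phi}$, so that $-s^2=\omega^2e^{-2i\phi}$. Consider the maximum of $\arg\tau-2\phi$ over the eigenvalues $\tau\in\mathbb D$ of $B_\delta(s)$. It is continuous in $\phi$, positive at $0$ and negative at $\pi/8$. So there are $s_0\in\C_+$ and an eigenvalue $\tau$ of $B_\delta(s_0)$ such that $\mu_0=-1/(s_0^2\tau)$ is positive. The operator $I+\mu_0s_0^2B_\delta(s_0)$ is not injective.

{\em Step 3: a smooth density.} Let $0\leq\vartheta\in C_c^\infty(-1,1)$ have integral $1$. For $0<\eta<\delta/2$ define
\[
\rho_\eta(x)=1+\frac{\mu_0\delta}{\eta|x|^2}\,\vartheta\Big(\frac{|x|-\delta}\eta\Big).
\]
In the coordinates $x=(\delta+\eta t)X$ we have $(\rho_\eta-1)\,dx=\mu_0\delta\,\vartheta(t)\,dt\,dX$. For $0\leq\eta<\delta/2$, let $B^\eta(s)$ be the operator on $L^2(\vartheta\,dt\,dX)$ with kernel
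\[
\delta G\big(s;(\delta+\eta t)X,(\delta+\eta t')Y\big).
\]
This kernel is bounded by $C|X-Y|^{-1}$ and is continuous for $X\neq Y$. Hence $B^\eta(s)$ is compact and holomorphic in $\C_+$, and $B^\eta(s)\to B^0(s)$ in norm as $\eta\to0$, locally uniformly in $s$.

On functions independent of $t$, the operator $B^0(s)$ coincides with $B_\delta(s)$. Thus $I+\mu_0s^2B^0(s)$ is not invertible at $s_0$. It is invertible for real $s>0$, because $G(s)$ is then nonnegative on $L^2(Q_b)$, and so are the $B^\eta(s)$ and their limit. By the analytic Fredholm theorem, it is invertible on the boundary of a small disc in $\C_+$ centered at $s_0$.

Suppose that $I+\mu_0s^2B^\eta(s)$ were invertible in this whole disc for a sequence $\eta\to0$. By the maximum principle its inverse at $s_0$ would stay bounded, and $I+\mu_0s_0^2B^0(s_0)$ would be invertible. This is false. Hence, for small $\eta>0$, there are $s_1\in\C_+$ and $g\neq0$ with $g+\mu_0s_1^2B^\eta(s_1)g=0$. We take $\rho=\rho_\eta$ and
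\[
U=-s_1^2\,G(s_1)\big((\rho-1)g\big).
\]
Then $U=g$ where $\rho>1$. By Lemma \ref{lG}, $U$ is a nonzero solution of \eqref{weak} with $f=0$.

{\em Step 4: growth of the energy.} Let $0\leq\chi_1\in C_c^\infty(Q_a)$ be equal to $1$ on $\supp(\rho-1)$, and put $u_1=\chi_1\bar U$. This function is smooth by elliptic regularity. For every $N$ we have $\hat u^\sigma=\sum_{k<N}s^{-2k-2}(-P)^ku_1+O(|s|^{-2N})$ in a right half-plane, so $\E(t)$ is finite and continuous.

Suppose that $\E(t)=O(e^{2ct})$ with $0<c<\Re s_1$. Then $\hat u^\sigma$ is holomorphic for $\Re s>c$, with values in $H^1_0(Q_L)$. By analytic continuation it solves \eqref{weak} at $s_1$ with $f=u_1$. Testing with $U$, we obtain
\[
0=\mathfrak a_{s_1}\big(\hat u^\sigma(s_1),U\big)=\int\rho\chi_1|U|^2>0,
\]
a contradiction.
\end{proof}

\appendix
\section{Some facts on Laplace transforms}

We use the classical formula \cite[\S4.15]{Erd}
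\begin{equation}\label{bessel}
\int_r^\infty e^{-wt}J_0\big(\nu\sqrt{t^2-r^2}\big)\,dt=\frac{e^{-r\sqrt{w^2+\nu^2}}}{\sqrt{w^2+\nu^2}},\qquad\Re w>0,\ r>0,\ \nu\geq0,
\end{equation}
where the square root is the principal one. Let $z,\beta\in\R^3$ satisfy $z\neq0$ and $z\cdot\beta\geq0$. Put
\[
r=|z|,\qquad m=\frac{z\cdot\beta}{r^2},\qquad\nu=\Big(\frac{|\beta|^2}{r^2}-m^2\Big)^{1/2}.
\]
For $\Re s>-m$ we define
\begin{equation}\label{Phi}
d=r\sqrt{(s+m)^2+\nu^2},\qquad\Phi(s;z,\beta)=\frac{s\,e^{-d}}{4\pi d}.
\end{equation}
Then $d^2=\sum_j(sz_j+\beta_j)^2$. For $s>0$, the function $\Phi$ is the fundamental solution of $-\Delta+s^2$ evaluated at $z+\beta/s$.

\begin{lem}
For $\Re s>-m$ we have
\begin{equation}\label{Red}
\Re d\geq r(\Re s+m).
\end{equation}
For $s\in\C_+$, and with $q(t)=e^{-mt}J_0(\nu\sqrt{t^2-r^2})$, we have
\begin{equation}\label{Phitime}
\Phi(s;z,\beta)=\frac1{4\pi r}\Big(e^{-sr}e^{-mr}+\int_r^\infty e^{-st}q_t(t)\,dt\Big).
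\end{equation}
\end{lem}
\begin{proof}
Write $s+m\pm i\nu=r_\pm e^{i\phi_\pm}$ with $|\phi_\pm|<\pi/2$. Then
\[
(\Re d/r)^2=r_+r_-\cos^2\frac{\phi_++\phi_-}2\geq r_+r_-\cos\phi_+\cos\phi_-=(\Re s+m)^2 .
\]
By \eqref{bessel}, $4\pi r\Phi=s\int_r^\infty e^{-st}q(t)\,dt$, and an integration by parts gives \eqref{Phitime}.
\end{proof}

The next lemma is a form of Sommerfeld's plane wave expansion. For an entire function $\psi$ and $p\geq0$, let $\|\psi\|_p=\sup_{t\in\C}e^{-p|t|}|\psi(t)|$. If this norm is finite, and if $\lambda\neq0$ satisfies $|\lambda|\geq2p$, we set
\[
\cI\psi(t)=\frac1\lambda\int_0^\infty e^{-\tau}\psi(t+\tau/\lambda)\,d\tau .
\]
A direct estimate and an integration by parts give
\begin{equation}\label{Iprop}
\|\cI\psi\|_p\leq\frac2{|\lambda|}\|\psi\|_p,\qquad\frac{d}{dt}\big(e^{-\lambda t}\cI\psi(t)\big)=-e^{-\lambda t}\psi(t).
\end{equation}

\begin{lem}\label{lplane}
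Let $n\in\Z^3\setminus\{0\}$, $s\in\overline{\C_+}$ and $\zeta\in\R^3$ with $|\zeta|\leq L/2$. Put $\hat n=n/|n|$, $\lambda=2(sL+\alpha)|n|$ and $p=2|s||\zeta|$. For $t\in\C$, let $\varphi(t)$ be the mean of $e^{s\zeta\cdot\xi}$ over the circle
\[
\mathcal C_t=\big\{\xi=t\hat n+\sqrt{1-t^2}\,\eta:\ \eta\in\Sp,\ \eta\cdot n=0\big\}\subset\C^3 .
\]
Then $\varphi$ is entire, $\|\varphi\|_p\leq e^p$, $|\lambda|\geq2p$, and
\[
\Phi(s;\zeta-2Ln,-2\alpha n)=\frac s{4\pi}\,e^{-\lambda}\,\cI\varphi(1).
\]
\end{lem}
\begin{proof}
The bounds follow from $|\zeta\cdot\xi|\leq2|\zeta|(1+|t|)$ and $|\lambda|\geq2L|s|$. If $\zeta'$ is the component of $\zeta$ orthogonal to $n$, then $\varphi(t)=e^{st\zeta\cdot\hat n}J_0(s|\zeta'|\sqrt{t^2-1})$, which is entire. For $s>0$ we have $d^2=(\lambda-s\zeta\cdot\hat n)^2+s^2|\zeta'|^2$. Formula \eqref{bessel} with $r=1$ gives
\[
\frac{e^{-d}}d=\int_1^\infty e^{-\lambda t}\varphi(t)\,dt=e^{-\lambda}\cI\varphi(1).
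\]
The first and the last expressions are holomorphic in $\C_+$ and continuous on $\overline{\C_+}$, so they agree there.
\end{proof}

We finish with two standard consequences of the Phragm\'en--Lindel\"of principle.

\begin{lem}\label{lPL}
Let $F$ take values in a Banach space. Assume that it is holomorphic in $\C_+$ and continuous on $\overline{\C_+}$, and that $\|F(s)\|\leq Ce^{C|s|}$.

(i) If $\|F(s)\|\leq Me^{c|\Im s|}$ on $i\R\cup[0,\infty)$, then this bound holds on $\overline{\C_+}$.

(ii) Suppose that $F$ is scalar, that $|F(s)|\leq Ce^{C|\Im s|}$, and that $F$ is integrable on $i\R$. Then the function $\frac1{2\pi}\int_\R e^{i\omega t}F(i\omega)\,d\omega$ vanishes for $t\leq0$, and its Laplace transform is $F$.
\end{lem}
\begin{proof}
For (i), apply the Phragm\'en--Lindel\"of principle to $e^{\pm ics}F(s)$ in the quadrant $\Re s>0$, $\pm\Im s>0$.

For (ii), let $\psi$ be measurable and compactly supported, with $|\psi|\leq1$. The function $s\mapsto\int F(s+i\omega)\psi(\omega)\,d\omega$ is bounded on $[0,\infty)$, and it is bounded by $\|F\|_{L^1(i\R)}$ on $i\R$. By (i) it is bounded on $\C_+$, hence bounded by $\|F\|_{L^1(i\R)}$ by the maximum principle. Taking the supremum over $\psi$, we see that $F$ belongs to the Hardy space $H^1(\C_+)$. For such functions the conclusion is classical \cite[Chapter 11]{Dur}.
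\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} M.~Averseng, J.~Galkowski, and E.~A. Spence. Cartesian PML truncation for the Helmholtz equation is exponentially accurate at high frequency. arXiv:2609.11343, 2026.

\bibitem{BGIK} D.~H. Baffet, M.~J. Grote, S.~Imperiale, and M.~Kachanovska. Energy decay and stability of a perfectly matched layer for the wave equation. {\em J. Sci. Comput.}, 81:2237--2270, 2019.

\bibitem{BJ} E.~B\'ecache and P.~Joly. On the analysis of B\'erenger's perfectly matched layers for Maxwell's equations. {\em M2AN Math. Model. Numer. Anal.}, 36:87--119, 2002.

\bibitem{BK} E.~B\'ecache and M.~Kachanovska. Stability and convergence analysis of time-domain perfectly matched layers for the wave equation in waveguides. {\em SIAM J. Numer. Anal.}, 59:2004--2039, 2021.

\bibitem{BKW} E.~B\'ecache, M.~Kachanovska, and M.~Wess. Convergence analysis of time-domain PMLs for 2D electromagnetic wave propagation in dispersive waveguides. {\em ESAIM Math. Model. Numer. Anal.}, 57:2451--2491, 2023.

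\bibitem{Ber} J.-P. B\'erenger. A perfectly matched layer for the absorption of electromagnetic waves. {\em J. Comput. Phys.}, 114:185--200, 1994.

\bibitem{Burq} N.~Burq. D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel. {\em Acta Math.}, 180:1--29, 1998.

\bibitem{CW} Z.~Chen and X.~Wu. Long-time stability and convergence of the uniaxial perfectly matched layer method for time-domain acoustic scattering problems. {\em SIAM J. Numer. Anal.}, 50:2632--2655, 2012.

\bibitem{DJ} J.~Diaz and P.~Joly. A time domain analysis of PML models in acoustics. {\em Comput. Methods Appl. Mech. Engrg.}, 195:3820--3853, 2006.

\bibitem{Dur} P.~L. Duren. {\em Theory of $H^p$ Spaces}. Academic Press, 1970.

\bibitem{DK} K.~Duru and G.~Kreiss. The perfectly matched layer (PML) for hyperbolic wave propagation problems: a review. arXiv:2201.03733, 2022.

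\bibitem{DZ} S.~Dyatlov and M.~Zworski. {\em Mathematical Theory of Scattering Resonances}. American Mathematical Society, 2019.

\bibitem{Erd} A.~Erd\'elyi, W.~Magnus, F.~Oberhettinger, and F.~G. Tricomi. {\em Tables of Integral Transforms}, volume~I. McGraw-Hill, 1954.

\bibitem{GLS} J.~Galkowski, D.~Lafontaine, and E.~A. Spence. Perfectly-matched-layer truncation is exponentially accurate at high frequency. {\em SIAM J. Math. Anal.}, 55:3344--3394, 2023.

\bibitem{HR} L.~Halpern and J.~B. Rauch. Perfectly matched layers on cubic domains for Pauli's equations. {\em Ann. Fac. Sci. Toulouse Math.}, 33:361--403, 2024.

\bibitem{Hor} L.~H\"ormander. {\em The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{LS} M.~Lassas and E.~Somersalo. Analysis of the PML equations in general convex geometry. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 131:1183--1207, 2001.

\bibitem{LMP} P.~D. Lax, C.~S. Morawetz, and R.~S. Phillips. Exponential decay of solutions of the wave equation in the exterior of a star-shaped obstacle. {\em Comm. Pure Appl. Math.}, 16:477--486, 1963.

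\bibitem{LLW} W.~Lu, J.~Lai, and H.~Wu. On wellposedness and convergence of UPML method for analyzing wave scattering in layered media. arXiv:1910.13932, 2019.

\bibitem{MS} R.~B. Melrose and J.~Sj\"ostrand. Singularities of boundary value problems I, II. {\em Comm. Pure Appl. Math.}, 31:593--617, 1978, and 35:129--168, 1982.

\bibitem{NV} H.-M. Nguyen and V.~Vinoles. Electromagnetic wave propagation in media consisting of dispersive metamaterials. {\em C. R. Math. Acad. Sci. Paris}, 356:757--775, 2018.

\bibitem{NP} S.~Nicaise and C.~Pignotti. Asymptotic behavior of dispersive electromagnetic waves in bounded domains. arXiv preprint, September 2019.

\bibitem{Rok} V.~Rokhlin. Diagonal forms of translation operators for the Helmholtz equation in three dimensions. {\em Appl. Comput. Harmon. Anal.}, 1:82--93, 1993.

\bibitem{Vai} B.~R. Vainberg. {\em Asymptotic Methods in Equations of Mathematical Physics}. Gordon and Breach, 1989.

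\bibitem{Vodev} G.~Vodev. On the exponential bound of the cutoff resolvent. {\em Serdica Math. J.}, 26:49--58, 2000.

\end{thebibliography}
\end{document}
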